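\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{\Lambda}
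\newcommand{\dt}{\partial_t}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Gibbs measure for the renormalized exponential NLS]
{Invariant Gibbs measure for the two-dimensional Schr\"odinger equation with renormalized exponential nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on $\T^2$ whose potential is a superposition of Wick ordered exponentials $:\!e^{\re(\bar zu)}\!:$ with $|z|\le\be$, for data distributed as the Gaussian free field. This includes the Liouville and sinh-Gordon interactions and their gauge invariant averages. The nonlinearity is then a Gaussian multiplicative chaos. We treat the range $\be^2<\frac{8\pi}{3+2\sqrt2}$. (i) For either sign of the interaction, we prove almost sure local existence and pathwise uniqueness (Theorem~\ref{THM:main}~(i)--(ii)). (ii) In the defocusing case, we show that the Galerkin approximations converge to a global flow which preserves the Gibbs measure (Theorem~\ref{THM:main}~(iii)). The proof does not expand the nonlinearity into multilinear terms. It bounds the linearized flow of an auxiliary Hamiltonian system by integrating by parts in the invariant measure at each time.
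\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The exponential NLS with critical dispersion}
This paper concerns the Cauchy problem, with rough random data, for the equation
\begin{equation}\label{NLS}
i\dt u+(\Delta-1)u=\int_\C z\,e^{z\cdot u}\,d\nu(z),\qquad (t,x)\in\R\times\T^2,
\end{equation}
where $\T^2=(\R/2\pi\Z)^2$ and $z\cdot u=\re(\bar zu)$. Throughout, $\nu\ne0$ is a finite real measure supported in the disc $\{|z|\le\be\}$, with $\be>0$. We call \eqref{NLS} defocusing when $\nu\ge0$. Its Hamiltonian is
\begin{equation}\label{H}
\frac12\int_{\T^2}|\Ld u|^2dx+\int_{\T^2}\int_\C e^{z\cdot u}\,d\nu(z)\,dx,\qquad \Ld=(1-\Delta)^{\frac12}.
\end{equation}
One Dirac mass gives the Liouville potential $e^{\be\re u}$, and two opposite ones give $\cosh(\be\re u)$. Radial measures give gauge invariant nonlinearities $f(|u|^2)u$ of exponential growth.

Exponential nonlinearities are the natural limit of the pure powers in dimension two; see \cite{CIMM} for the deterministic theory. Their Gibbs dynamics was studied by Robert \cite{Rob}, for the potential $e^{b|u|^2}$ and the dispersion $(-\Delta)^{\alpha/2}$ on a closed $d$-dimensional manifold. His results require $\alpha>d$, so that typical data are continuous. He leaves open the critical case $\alpha=d$, where the data are only distributions. This case contains the usual Schr\"odinger equation in dimension two. Invariant measures of another kind, carried by functions, are built in \cite{CM,LS}.

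For polynomial nonlinearities on $\T^2$ the problem has been solved. After his work on the circle \cite{Bo94}, Bourgain \cite{Bo96} treated the cubic equation. For higher powers, Oh and Thomann \cite{OT} obtained weak solutions, and Deng, Nahmod and Yue \cite{DNY1} obtained strong ones. We refer to \cite{DNY2,LW,WYZZ,BDNY} for further developments. The strong solutions in these works come from multilinear expansions. As pointed out in \cite[Remark 1.9]{Rob}, the estimates of \cite{DNY1} appear to grow factorially with the degree, which prevents one from summing them.

\subsection{Renormalization and the Gibbs measure}
The quadratic part of \eqref{H} defines the Gaussian free field $\mu$, which is the law of
\[
\frac1{2\pi}\sum_{n\in\Z^2}\frac{g_n}{\jb n}e^{in\cdot x}.
\]
Here the real and imaginary parts of the $g_n$ are independent standard Gaussians. We fix $0<s<1$ and regard $\mu$ as a measure on $H^{-s}(\T^2)$. For dyadic $K\ge1$, let $\Pi_K$ be the projector on the frequencies $|n|_\infty\le K$, and let $u_K=\Pi_Ku$. Each real component of $u_K(x)$ has variance $\sigma_K=\frac1{2\pi}\log K+O(1)$. The Wick ordered potential and nonlinearity are
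\begin{equation}\label{V}
v_K(y)=\int_\C e^{z\cdot y-\frac12|z|^2\sigma_K}d\nu(z),\qquad
V_K(u)=\int_{\T^2}v_K(u_K)\,dx,\qquad F_K(u)=(\nabla v_K)(u_K).
\end{equation}
The following statement goes back to H\o egh-Krohn \cite{HK}.

\begin{proposition}\label{PROP:Gibbs}
If $\be^2<4\pi$, then $V_K$ converges to some $V$ in $L^2(\mu)$, and $F_K$ converges to some $F$ in $L^2(\mu;H^{-2})$. If moreover $\nu\ge0$, the probability measures $\rho_K\propto e^{-V_K}\mu$ satisfy $\rho_K\le C\mu$. They converge in total variation to the Gibbs measure $\rho\propto e^{-V}\mu$, which is equivalent to $\mu$.
\end{proposition}

The heat and wave equations attached to the Liouville potential have received much attention. For the stochastic heat equation, introduced in \cite{Gar}, Oh, Robert and Wang \cite{ORW} proved local well-posedness for either sign when $\be^2<\frac{8\pi}{3+2\sqrt2}\approx1.37\pi$. In the defocusing case, Hoshino, Kawabi and Kusuoka \cite{HKK} reached $\be^2<8\pi$. The defocusing damped wave equation was treated in \cite{ORW} for $\be^2<\frac{32-16\sqrt3}5\pi\approx0.86\pi$; see \cite{FZ} for the sinh-Gordon potential. These arguments use the smoothing of the linear propagator, and often its positivity. The Schr\"odinger propagator has neither property.

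\subsection{Well-posedness and invariance of the Gibbs measure}
The renormalized form of \eqref{NLS} and its Galerkin approximation are
\begin{align}
i\dt u&=\Ld^2u+F(u),\label{WNLS}\\
i\dt u&=\Ld^2u+\Pi_NF_N(u).\label{WNLSN}
\end{align}
If $\nu\ge0$, conservation of the energy and Liouville's theorem show that \eqref{WNLSN} has a global flow $\Phi^N_t$ which preserves $\rho_N$. Since $F$ is only defined $\mu$-almost everywhere, a notion of solution to \eqref{WNLS} has to restrict the law of $u(t)$.

\begin{definition}\label{DEF:reg}
Let $u$ be a process with continuous paths in $H^{-s}$, defined on a finite measure space $(\Omega,\PP)$. We call $u$ \emph{regular} if the law of $u(t)$ has a density with respect to $\mu$ which is bounded in $L^q(\mu)$, locally uniformly in $t$, for each $q<\infty$. A \emph{regular solution} is a regular process such that almost every path solves \eqref{WNLS} in the sense of distributions.
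\end{definition}

No structure is imposed on the paths, and $u$ need not be a function of $u(0)$. Any stationary weak solution with law $\rho$ is regular.

\begin{theorem}\label{THM:main}
Assume that
\begin{equation}\label{range}
\be^2<\frac{8\pi}{3+2\sqrt2}.
\end{equation}
Then the following hold.

\noindent\textup{(i) (Pathwise uniqueness)} Two regular solutions on $[-T,T]$, defined on the same measure space and equal at time $0$, are almost surely equal.

\noindent\textup{(ii) (Almost sure local existence)} For each $\eps_0>0$ there are $T>0$, a Borel set $\Sigma$ with $\mu(\Sigma)\ge1-\eps_0$, and a Borel map $\Phi:\Sigma\to C([-T,T];H^{-s})$ such that $\Phi_0(u_0)=u_0$ and $\Phi$ is a regular solution on $(\Sigma,\mu)$.

\noindent\textup{(iii) (Global flow and invariance of the Gibbs measure)} If $\nu\ge0$, then $\Phi^N$ converges in $C(\R;H^{-s})$, in $\mu$-probability, to a Borel map $\Phi$. Under $\rho$, this map is a regular solution. For all $t,t'\in\R$ we have
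\[
(\Phi_t)_\#\rho=\rho,\qquad \Phi_{t+t'}=\Phi_t\circ\Phi_{t'}\quad\rho\text{-almost everywhere}.
\]
Every regular solution satisfies $u(t)=\Phi_t(u(0))$.
\end{theorem}

To our knowledge, this is the first well-posedness result for a Schr\"odinger equation with a renormalized exponential nonlinearity. The range \eqref{range} is the one obtained in \cite{ORW} for the heat equation without a sign condition, and it is larger than the range obtained there for the wave equation.

The threshold has a simple meaning. At frequency $K$ there are about $K^4$ parabolic cells in $[0,1]\times\T^2$, and one expects the maximum of $|u_K|$ over them to be about $\frac2{\sqrt\pi}\log K$. At such a point the potential can have size $K^{2\be/\sqrt\pi-\be^2/4\pi}$. Condition \eqref{range} keeps this below the kinetic energy $K^2$.

The proof has three steps. First, the laws of $u(t)$ force a regular solution to stay below a logarithmic barrier at all scales (Section~\ref{SEC:weak}). Above the barrier we damp the potential. This gives an auxiliary Hamiltonian whose potential at scale $K$ is $O(K^{2-\dl})$. It has a Gibbs measure for either sign of $\nu$, which is why we can treat the focusing case.

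Second, we transport test functions by the auxiliary flow truncated at frequency $N$. This reduces uniqueness to a bound on the linearized flow by a small power of $N$ (Section~\ref{SEC:strong}).

The third step is to prove this bound (Section~\ref{SEC:lin}). We need the norm of operators of the form $\int e^{it\Ld^2}g(u(t))e^{-it\Ld^2}dt$ along the \emph{nonlinear} flow. Nothing is known about the joint law of $u$ at two times. However, we can integrate by parts in the invariant measure at each time separately. The resulting variance involves the linearized flow and, because the chaos is positive, the same kind of operator norm that we want to bound. Once an explicit part of finite rank is removed, this variance gains a power of the frequency, and a continuity argument closes.

Several tools are borrowed. Discarding the points where the field is too thick is standard for multiplicative chaos \cite{Ber}. The use of transported test functions comes from the theory of DiPerna and Lions \cite{DPL,AF}. Invariance was used as a tool in the local theory by Bourgain and Bulut \cite{BB}. Our moment computation follows the proof of the noncommutative Khintchine inequality by integration by parts \cite{Tr}; see \cite{HT} for nonlinear versions. Lemma~\ref{LEM:collapse} is a weighted form of the collapsing estimates of \cite{KM,KSS}. The compactness argument is that of \cite{BTT,OT}, and we pass from uniqueness to convergence as in \cite{GK}.

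\begin{remark}[The potential $e^{b|u|^2}$]
For $d\nu=\frac1{4\pi b}e^{-|z|^2/4b}dz$, formula \eqref{V} gives
\[
v_K(y)=\frac1{1+2b\sigma_K}\exp\Big(\frac{b|y|^2}{1+2b\sigma_K}\Big),
\]
which is the renormalization of $e^{b|u|^2}$ proposed in \cite[Remark 1.2]{Rob}. Theorem~\ref{THM:main} applies, for every $b>0$, after this Gaussian weight is restricted to a disc satisfying \eqref{range}. It does not cover the unrestricted weight, and we do not settle that case.
\end{remark}

\begin{remark}[Other limitations]
We do not know whether uniqueness persists beyond \eqref{range}. There one expects peaks at arbitrarily small scales where the potential dominates the dispersion. Also, Lemmas~\ref{LEM:net} and~\ref{LEM:collapse} use the arithmetic of the square torus, so we make no claim for general surfaces.
\end{remark}

\section{Study of the renormalized potential}\label{SEC:pot}

We prove Proposition~\ref{PROP:Gibbs} in Subsection~\ref{SUB:back}. The auxiliary potential is defined in Subsection~\ref{SUB:barrier}, and its large deviation bounds are proved in Subsection~\ref{SUB:dev}.

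\subsection{Notation and Gaussian background}\label{SUB:back}
We view $\HH=L^2(\T^2;\C)$ as a real Hilbert space and set $\HH_K=\Pi_K\HH$. Gradients of functionals refer to this structure. The letters $J,K,L,N,R$ denote dyadic integers. We set $\Pi_{1/2}=0$, $\sigma_{1/2}=0$ and
\[
\Delta_K=\Pi_K-\Pi_{K/2},\qquad \xi_K=\Delta_Ku,\qquad s_K=\sigma_K-\sigma_{K/2}\sim1.
\]
The real and imaginary parts of $\xi_K$ are $\xi_K^1$ and $\xi_K^2$. Under $\mu$ the $\xi_K$ are independent, and $\E_K$ denotes the conditional expectation given $u_K$. We write $\int$ and $\fint$ for the integral and the mean over $\T^2$. The notation $K^{O(1)}$ stands for a quantity bounded by $CK^m$, where $m$ is an \emph{absolute} constant.

The covariance operator of $\xi_K$ has norm $O(K^{-2})$. Hence the Gaussian Poincar\'e inequality in $L^p$ \cite{Pis} gives, for a smooth function $Y$ of $u_K$ and $p\ge2$,
\begin{equation}\label{Poinc}
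\E_{K/2}|Y-\E_{K/2}Y|^p\le(C\sqrt p\,K^{-1})^p\;\E_{K/2}\|\Delta_K\nabla Y\|_{L^2}^p.
\end{equation}
Let $w_K$ be defined as $v_K$, with $|\nu|$ in place of $\nu$. For each $x$, the sequences $v_K(u_K(x))$, $F_K(u)(x)$ and $w_K(u_K(x))$ are martingales. The derivatives of order $j$ of $v_K$ and $w_K$ are bounded by $\be^jw_K$.

\begin{proof}[Proof of Proposition~\ref{PROP:Gibbs}]
We have $\E_\mu w_K(u_K(x))^2\le CK^{\be^2/2\pi}$. By \eqref{Poinc},
\[
\E_\mu|\jb{F_K-F_{K/2},\varphi}|^2\le CK^{-2+\be^2/2\pi}\|\varphi\|_{L^2}^2 .
\]
Summing over $K$ and over the Fourier basis gives the convergence of $F_K$. The same argument applies to $V_K$. If $\nu\ge0$, then $0<e^{-V_K}\le1$, and the remaining claims follow from dominated convergence.
\end{proof}

\subsection{The potential with a barrier}\label{SUB:barrier}
From now on we assume \eqref{range}, that is $\be<(4-2\sqrt2)\sqrt\pi$. We can then fix $\kappa>\kappa'>2/\sqrt\pi$ and $\dl\in(0,1)$ with $\be\kappa-\be^2/4\pi\le2-2\dl$. The function $r\mapsto r\kappa-r^2/4\pi$ is increasing on $[0,\be]$, so
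\begin{equation}\label{wbound}
w_K(y)\le CK^{2-2\dl}e^{\be(|y|-\kappa\log K)_+}.
\end{equation}
We set $\eps=\dl^2/1000$.

Let $\chi$ be smooth and nonincreasing on $[0,\infty)$, with $\chi=1$ on $[0,2]$ and $\chi(r)=1/r$ for $r\ge3$. Given $A\ge1$, define $\vartheta_{1/2}=1$ and
\[
\vartheta_K=\chi\Big(\frac1A\sum_{L\le K}L^{-\be\kappa}e^{\be\jb{u_L}}\Big)\prod_{L\le K}\chi\Big(\frac{e^{\be\jb{\xi_L}}}{AL^\eps}\Big).
\]
We then set
\[
\wt v_K=\vartheta_Kv_K(u_K),\qquad b_K=\vartheta_Kw_K(u_K),\qquad
b_K^*=b_{K/2}\;e^{\be\jb{\xi_K}}\chi\Big(\frac{e^{\be\jb{\xi_K}}}{AK^\eps}\Big).
\]
Constants may depend on $A$, $\nu$ and the parameters just fixed.

Each of these quantities is a smooth function of the variables $(\xi_L)_{L\le K}$, which we evaluate at $\xi_L=\xi_L(x)$. We call such a function \emph{local of level $K$}. We write $\partial_L$ for the gradient in $\xi_L$, and $\partial^\alpha$ for a derivative in any of the variables. A local function $g$ of level $K$ is \emph{tame} if $|\partial^\alpha g|\le C_{|\alpha|}b_K^*$ for all $\alpha$. For $J\le K$, let
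\[
g_J=\E_Jg-\E_{J/2}g,\qquad
G_Jg=\int_0^1\E'\big[(\partial_J\E_Jg)\big(\xi_1,\dots,\xi_{J/2},\,r\xi_J+\sqrt{1-r^2}\,\xi'\big)\big]dr,
\]
where $\xi'$ is a centered Gaussian vector in $\R^2$ with covariance $s_J\mathrm{Id}$. For $J>K$ both are zero.

\begin{lemma}\label{LEM:tame}
The following hold, with constants independent of $J\le K$.

\noindent\textup{(i)} We have $b_K\le b_K^*\le CK^\eps b_{K/2}$ and $b_K^*\le CK^{2-\dl}$. Moreover $\E_Jb_K\le b_J$ and $\E_{K/2}b_K^*\le Cb_{K/2}$.

\noindent\textup{(ii)} We have $|\partial^\alpha\wt v_K|+|\partial^\alpha b_K|\le C_{|\alpha|}b_K$, and $b_K^*$ is tame.

\noindent\textup{(iii)} If $g$ is tame of level $K$, then $\E_Jg$, $g_J$ and $G_Jg$ are tame of level $J$, and
\begin{equation}\label{Stein}
g_J=\xi_J\cdot G_Jg-s_J\dv_{\xi_J}G_Jg .
\end{equation}
\end{lemma}

\begin{proof}
We have $\chi(r)\sim(1+r)^{-1}$, so $b_K^*\sim b_{K/2}\min(e^{\be|\xi_K|},K^\eps)$, and \eqref{wbound} gives $b_K\le CK^{2-2\dl}$. Also $\vartheta_K$ is nonincreasing in $K$, and $w_K(u_K)\le e^{\be|\xi_K|}w_{K/2}(u_{K/2})$. With the martingale property this proves (i).

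For (ii), note that $|r^j\chi^{(j)}(r)|\le C_j\chi(r)$. Each argument of $\chi$ has derivatives bounded by a multiple of itself, and each factor in the product over $L$ depends on one variable only.

The bounds in (iii) follow from (i) and from the description of $b_J^*$ above. To get \eqref{Stein}, differentiate $\E'[(\E_Jg)(\dots,r\xi_J+\sqrt{1-r^2}\,\xi')]$ in $r$, integrate by parts in $\xi'$, and integrate over $0\le r\le1$.
\end{proof}

The auxiliary equation is
\begin{equation}\label{aux}
i\dt u=\Ld^2u+\nabla\wt V_N(u),\qquad \wt V_N=\int\wt v_N,\qquad \nabla\wt V_N=\sum_{L\le N}\Delta_L\partial_L\wt v_N .
\end{equation}
Its nonlinearity is globally Lipschitz. It therefore has a global flow $\Psi_t$, which is linear on the frequencies above $N$ and preserves the probability measure $\wt\rho_N\propto e^{-\wt V_N}\mu$. Let
\begin{equation}\label{adm}
\mathfrak a(u)=\sum_L\Big(L^{-\be\kappa}e^{\be(1+\|u_L\|_\infty)}+L^{-\eps}e^{\be(1+\|\xi_L\|_\infty)}\Big).
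\end{equation}
If $\mathfrak a(u)\le A$, then $\vartheta_K\equiv1$ for all $K$, and $\nabla\wt V_N(u)=\Pi_NF_N(u)$.

\subsection{Large deviation bounds}\label{SUB:dev}
Multiplicative chaos has only finitely many moments. With the barrier, it has exponential tails.

\begin{lemma}\label{LEM:conc}
Let $\varphi:\T^2\to[0,1]$ be measurable. For all $K,L$ and $p\ge2$,
\[
\Big\|\int\varphi\,b_K\Big\|_{L^p(\mu)}\le C\Big(L^{2-\dl}\int\varphi+pL^{-\dl}\Big).
\]
\end{lemma}

\begin{proof}
For $K\le L$ this follows from Lemma~\ref{LEM:tame}~(i). Otherwise let $Y_J=\int\varphi b_J$ and $y=\max_{L\le J\le K}\|Y_J\|_p$. We have $\|\Delta_J\nabla Y_J\|_{L^2}^2\le CJ^{2-\dl}Y_J$, so \eqref{Poinc} gives
\begin{equation}\label{incr}
\|Y_J-\E_{J/2}Y_J\|_p\le C\big(pJ^{-\dl}\|Y_J\|_p\big)^{\frac12}.
\end{equation}
Since $0\le\E_{J/2}Y_J\le Y_{J/2}$, we obtain $y\le CL^{2-\dl}\int\varphi+C(pL^{-\dl}y)^{1/2}$. This implies the claim.
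\end{proof}

We now define the quantities to be controlled at fixed time. Let $C_1$ be a large absolute constant. Given a large $R$, set $q_R(u)=R^{-1}\|u_R\|_{L^2}$, and for $K>R$ set
\[
q_K(u)=\max\Big\{K^\eps\Big|\int(b_K-\E_{K/2}b_K)\Big|,\ \Big|\int(b^*_K-\E_{K/2}b^*_K)\Big|,\ C_1^{-1}\|\xi_K\|_{L^2}\Big\}.
\]
For a primitive vector $\theta\in\Z^2$, let $P_\theta$ be the projector on the frequencies $\Z\theta$. It averages over the closed geodesics $\{\theta\cdot x=\text{const}\}$. For $J\le N$, let $\Omega_J$ be the set of $u$ such that
\begin{equation}\label{Omega}
\sum_{|\theta|\le J^{1-\dl/2}}\frac{\|P_\theta b_J^*\|_\infty}{|\theta|}\le J^{1-100\eps},
\qquad \|\Delta_J\Ld^{-2}\partial_J\wt v_N\|_\infty\le J^{-\dl/2}.
\end{equation}

\begin{corollary}\label{COR:static}
The following hold uniformly in $N$ and $R$.

\noindent\textup{(i)} The densities $d\wt\rho_N/d\mu$ and $d\mu/d\wt\rho_N$ are bounded in $L^q(\mu)$ for each $q<\infty$.

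\noindent\textup{(ii)} For $R\le K\le N$, we have $\wt\rho_N\big(\sup_{0\le t\le1}q_K(\Psi_tu)\ge1\big)\le K^{O(1)}e^{-K^\eps/4}$.

\noindent\textup{(iii)} We have $\wt\rho_N(\Omega_J^c)\le Ce^{-J^\eps/2}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{LEM:conc} with $\varphi=1$ and with $L$ large depending on $q$. This gives $\E_\mu\exp(q\int b_N)\le C_q$. Since $|\wt V_N|\le\int b_N$, (i) follows. In particular $\wt\rho_N(E)\le C\mu(E)^{1/2}$ for every event $E$.

By \eqref{incr} and its analogue for $b_K^*$, the two integrals in $q_K$ have $L^p(\mu)$ norm at most $CpK^{-\dl/2+\eps}$. The $L^2$ norms in $q_K$ and $q_R$ are handled by Gaussian concentration. Thus $\mu(q_K\ge\frac12)\le Ce^{-K^\eps}$. Next, $q_K$ is a $K^{O(1)}$-Lipschitz function of $u_K$, and along \eqref{aux} we have
\begin{equation}\label{dtxi}
\|\dt\xi_L\|_\infty\le CL^3\|\xi_L\|_{L^2}+CL^2\int b_N .
\end{equation}
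Bound $\sup_t(q_K(\Psi_tu)-\frac12)_+$ by its initial value plus the integral of the modulus of its time derivative. The invariance of $\wt\rho_N$ and the Cauchy--Schwarz inequality then give (ii).

For (iii) we may take $J$ large. Every exceptional event below has $\mu$-measure at most $J^{O(1)}e^{-cJ^{2\eps}}$. The kernel of $\Delta_J\Ld^{-2}$ is bounded, and its $L^1$ norm is $O(J^{-2}\log^2J)$. So Lemma~\ref{LEM:conc} with $L=J$ and $p=J^{2\eps}$ gives the second bound in \eqref{Omega}, with room to spare, at any given point. A grid and Bernstein's inequality make it uniform.

For the first bound we may assume $\sum_{L\le J}\|\nabla\xi_L\|_\infty\le J^{1+\eps}$. Then $|\nabla_x\log b_{J/2}|\le CJ^{1+\eps}$. For each $\theta$, cut $\T^2$ into strips $\mathcal S=\{\theta\cdot x\in\text{arc}\}$ of area $|\mathcal S|\sim|\theta|J^{-1-\eps}\le J^{-\dl/2}$. These strips have width $\sim J^{-1-\eps}$, so
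\[
\|P_\theta b_J^*\|_\infty\le C|\theta|^{-1}J^{1+2\eps}\max_{\mathcal S}\int_{\mathcal S}b_{J/2}.
\]
By Lemma~\ref{LEM:conc} with $L\sim J^{\dl/4}$ and $p=J^{2\eps}$, we may assume that all these integrals are at most $CJ^{2\eps-\dl^2/4}=CJ^{-248\eps}$. Since $\sum_{|\theta|\le J}|\theta|^{-2}\le C\log J$, the first bound follows.
\end{proof}

\section{A priori bounds and weak solutions}\label{SEC:weak}

In this section we show that regular solutions stay below the barrier. This is where we use $\kappa'>2/\sqrt\pi$. Constants may depend on $T$ and on the density bounds in Definition~\ref{DEF:reg}, but not on $N$.

\begin{lemma}\label{LEM:barrier}
Let $u$ be a regular process on $[-T,T]$ which solves \eqref{WNLS}, \eqref{WNLSN} or \eqref{aux}. There is $c>0$ such that for all $K$,
\[
\PP\Big(\sup_t\|u_K(t)\|_\infty\ge\kappa'\log K\ \text{ or }\ \sup_t\|\xi_K(t)\|_\infty\ge\frac\eps{2\be}\log K\Big)\le CK^{-c}.
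\]
In particular $\sup_t\mathfrak a(u(t))<\infty$ almost surely.
\end{lemma}

\begin{proof}
We may take $K$ large. Let $(y,a)$ be either $(u_K,\kappa'\log K)$ or $(\xi_K,\frac\eps{2\be}\log K)$. Let $\psi(r)=\min(1,(r-a+2)_+)$ and $\Xi=\int\psi(|y|)$. If $\|y\|_\infty\ge a$, then Bernstein's inequality gives $|y|\ge a-1$ on a disc of radius $c/(Ka)$. In that case $\Xi\ge c(Ka)^{-2}$. Since $\pi\kappa'^2>4$, it suffices to prove
\begin{equation}\label{Xi}
\E\sup_t\Xi\le K^{2-\pi\kappa'^2+o(1)}.
\end{equation}

Let $B_x=\{|y(x)|\ge a-2\}$, so that $\mu(B_x)\le K^{-\pi\kappa'^2+o(1)}$. We have $\sup_t\Xi\le\Xi(0)+\iint\mathbf 1_{B_x}|\dt y|\,dx\,dt$. The equation expresses $\dt y(t,x)$ as a function of $u(t)$ whose $L^2(\mu)$ norm is $K^{O(1)}$. By regularity, for $Y\ge0$ and any $c,m>0$,
\[
\E Y(u(t))\le K^c\,\E_\mu Y+C_{c,m}K^{-m}\|Y\|_{L^2(\mu)}.
\]
So we may estimate $\mathbf 1_{B_x}|\dt y(x)|$ under $\mu$.

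The linear term $\Ld^2y(x)$ is Gaussian of size $K^2$. By H\"older's inequality its contribution is acceptable. The modulus of the nonlinear term has conditional expectation, given $u_K$, at most $k*w_{K'}(u_{K'})$. Here $K'\le K$ and $\|k\|_{L^1}\le C\log^3K$. By Jensen's inequality and \eqref{wbound}, for every $x'$,
\[
\E_\mu\big[\mathbf 1_{B_x}w_{K'}(u_{K'}(x'))\big]\le CK^2\mu(B_x)+\E_\mu\big(w_K(u_K(x'))-CK^2\big)_+\le K^{2-\pi\kappa'^2+o(1)}.
\]
This proves \eqref{Xi}. The last claim follows from the Borel--Cantelli lemma, since $\kappa'<\kappa$.
\end{proof}

\begin{lemma}\label{LEM:tight}
Let $u^{(j)}$ solve \eqref{WNLSN} on $[-T,T]$ with $N=N_j\to\infty$. Assume that these processes are regular, with bounds uniform in $j$. Then their laws are tight on $C([-T,T];H^{-s})$, and every limit point is the law of a regular solution.
\end{lemma}

\begin{proof}
By Proposition~\ref{PROP:Gibbs} and H\"older's inequality, $\E\int\|\dt u^{(j)}\|_{H^{-4}}^{3/2}dt$ is bounded. With Lemma~\ref{LEM:barrier}, this shows that $u^{(j)}$ is bounded in probability in $C^{1/3}_tH^{-4}\cap L^\infty_tH^{-s/2}$. Tightness follows, and the density bounds pass to the limit.

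To pass to the limit in the equation, replace $\Pi_{N_j}F_{N_j}$ and $F$ by the continuous map $F_K$. By Proposition~\ref{PROP:Gibbs} and the density bounds, the errors tend to zero in $L^1(\PP;L^1_tH^{-2})$ as $j,K\to\infty$.
\end{proof}

\section{Uniqueness and strong invariance of the Gibbs measure}\label{SEC:strong}

Here we deduce Theorem~\ref{THM:main} from the following bound on the auxiliary flow, whose proof occupies Section~\ref{SEC:lin}. We restrict $\Psi_t$ to $\HH_N$ and write $S(t)=D\Psi_t(u_0)$. Since $S(t)$ is symplectic,
\begin{equation}\label{sympl}
\nabla(Y\circ\Psi_{-t})(\Psi_tu_0)=(S(t)^{-1})^*\nabla Y(u_0)=-iS(t)\,i\nabla Y(u_0).
\end{equation}

\begin{proposition}\label{PROP:lin}
Fix $A\ge1$. For every large $R$ and every $N\ge N_0(R)$, there is a Lipschitz function $\Theta:\HH_N\to[0,1]$ such that
\[
\wt\rho_N(\Theta\ne1)\le R^{-20},\qquad \|\nabla\Theta\|_{L^2(\wt\rho_N)}\le N^{\dl/10}.
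\]
Moreover, if $\Theta(u_0)>0$, then for all $\phi\in\HH_N$,
\begin{equation}\label{linbound}
\sup_{0\le t\le R^{-4}}\|S(t)\phi\|_{L^2}^2+\int_0^{R^{-4}}\!\!\int b_N(\Psi_tu_0)\,|S(t)\phi|^2\,dx\,dt\le N^{\dl/10}\|\phi\|_{L^2}^2 .
\end{equation}
\end{proposition}

\subsection{Pathwise uniqueness}

\begin{proof}[Proof of Theorem~\ref{THM:main}~(i)]
Let $u,u'$ be the two solutions. Complex conjugation reverses time and reflects $\nu$, so we only consider positive times. Restricting $\PP$ to an event preserves regularity. By Lemma~\ref{LEM:barrier} we may therefore assume that $\mathfrak a(u(t))\le A$ and $\mathfrak a(u'(t))\le A$ for all $t$, for some fixed $A$.

Let $0<t_1\le R^{-4}$ and let $\varphi$ be a bounded Lipschitz function of finitely many Fourier modes. For large $N$ set
\[
f_0=\Theta\cdot(\varphi\circ\Psi_{t_1}),\qquad f_t=f_0\circ\Psi_{-t}.
\]
Proposition~\ref{PROP:lin} gives $\|\nabla f_0\|_{L^2(\wt\rho_N)}\le CN^{\dl/10}$. By \eqref{sympl}, \eqref{linbound} and the invariance of $\wt\rho_N$,
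\begin{equation}\label{gradf}
\int_0^{t_1}\E_{\wt\rho_N}\int b_N|\nabla f_t|^2\,dx\,dt\le CN^{3\dl/10}.
\end{equation}

The law of $u_N(t)$ is absolutely continuous, so the chain rule applies to the locally Lipschitz function $f$ for almost every time and path. Since $f$ is transported by \eqref{aux} and $\mathfrak a(u(t))\le A$, we get
\[
\frac d{dt}f_t(u_N(t))=\jb{i\nabla f_t,F-F_N}(u(t))=Y_t(u(t)),\qquad
Y_t:=\sum_{K>N}\jb{i\nabla f_t,\vartheta_{K/2}(F_K-F_{K/2})}.
\]
Under $\mu$ the terms of $Y_t$ are martingale differences. By \eqref{Poinc} and Lemma~\ref{LEM:tame}~(i),
\[
\E_NY_t^2\le C\sum_{K>N}K^{-2}\,\E_N\int b_{K/2}^2|\nabla f_t|^2\le CN^{-\dl}\int b_N|\nabla f_t|^2 .
\]
Regularity, Jensen's inequality and Corollary~\ref{COR:static}~(i) give
\[
\E|Y_t(u(t))|\le C\|Y_t\|_{L^{3/2}(\mu)}\le C\big\|(\E_NY_t^2)^{\frac12}\big\|_{L^{3/2}(\mu)}\le C\big(\E_{\wt\rho_N}\E_NY_t^2\big)^{\frac12}.
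\]
With \eqref{gradf} we obtain $\E|f_{t_1}(u_N(t_1))-f_0(u_N(0))|\le CN^{-\dl/4}$. The same holds for $u'$. As $u(0)=u'(0)$, the difference $f_{t_1}(u_N(t_1))-f_{t_1}(u'_N(t_1))$ tends to zero in measure as $N\to\infty$.

Now $f_{t_1}=\varphi$ outside the set $\{\Theta\circ\Psi_{-t_1}\ne1\}$. This set does not depend on $\varphi$. By the Cauchy--Schwarz inequality, the event that it contains $u_N(t_1)$ or $u'_N(t_1)$ has measure at most $CR^{-10}$. Let $N\to\infty$ for any finite family of functions $\varphi$, and then exhaust a countable family which separates points. We get
\[
\PP\big(u(t_1)\ne u'(t_1)\big)\le CR^{-10},
\]
where $C$ depends on $A$ and on the density bounds, but not on $R$.

Restrict $\PP$ to the event $\{u(t_1)=u'(t_1)\}$ and repeat. Any $t\in[0,T]$ is reached in $O(R^4)$ steps, so $\PP(u(t)\ne u'(t))\le CR^{-6}$. We conclude by letting $R\to\infty$ and using the continuity of the paths.
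\end{proof}

\subsection{Local existence, the global flow and invariance}

\begin{proof}[Proof of Theorem~\ref{THM:main}~(ii)]
Gaussian tail bounds show that $\mathfrak a<\infty$ holds $\mu$-almost surely. Let $\eps_1=\eps_0/6$ and choose $A$ with $\mu(\mathfrak a\le A/2)\ge1-\eps_1$. Consider the solution $u(t)=\Psi_tu_0$ of \eqref{aux}, where $u_0$ has law $\mu$. By Corollary~\ref{COR:static}~(i) it is regular, uniformly in $N$.

By Lemma~\ref{LEM:barrier} there is $K_1$ such that, outside an event of measure $\eps_1$, the terms $L>K_1$ in \eqref{adm} add up to at most $A/4$ for all $|t|\le1$. By \eqref{dtxi} there is $T>0$, independent of $N$, such that outside another event of measure $\eps_1$ the sum of the other terms varies by at most $A/4$ on $[-T,T]$. So on an event of measure at least $1-3\eps_1$, we have $\mathfrak a(u(t))\le A$ and $u$ solves \eqref{WNLSN} on $[-T,T]$.

Restrict to this event and apply Lemma~\ref{LEM:tight}. We obtain a regular solution whose initial law is $m\mu$, with $0\le m\le1$ and $\int m\,d\mu\ge1-3\eps_1$. Two copies of it which are conditionally independent given the datum agree, by (i). Hence the solution is a Borel function $\Phi$ of its datum. It remains to take $\Sigma=\{m\ge\frac12\}$, up to a null set.
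\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:main}~(iii)]
The martingale $V_N$ is nonnegative, so the sets $\Sigma_B=\{\sup_NV_N\le B\}$ exhaust the space up to a null set. We have $\mathbf 1_{\Sigma_B}\mu\le e^B\rho_N$. By invariance of $\rho_N$, the law of $\Phi^N_t$ on $(\Sigma_B,\mu)$ is at most $Ce^B\mu$ for all $N$ and $t$.

Let $N_j,N_j'\to\infty$. By Lemma~\ref{LEM:tight} the joint laws of $(\Phi^{N_j},\Phi^{N'_j})$ on $\Sigma_B$ are tight. Any limit point is a pair of regular solutions with the same datum, so it is carried by the diagonal by (i). Therefore $\Phi^N$ is a Cauchy sequence in $\mu$-probability. Its limit $\Phi$ is a regular solution on each $\Sigma_B$.

For $\varphi$ bounded and continuous, pass to the limit in $\int\varphi\circ\Phi^N_t\,d\rho_N=\int\varphi\,d\rho_N$, using Proposition~\ref{PROP:Gibbs}. This gives $(\Phi_t)_\#\rho=\rho$, so $\Phi$ is regular under $\rho$. If $u$ is any regular solution, apply (i) to $u$ and $\Phi(u(0))$ on the event $\{u(0)\in\Sigma_B\}$. This gives $u=\Phi(u(0))$. The group property is the case $u(t)=\Phi_{t+t'}(u_0)$.
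\end{proof}

\section{Study of the linearized flow}\label{SEC:lin}

It remains to prove Proposition~\ref{PROP:lin}. We introduce the function spaces in Subsection~\ref{SUB:spaces} and remove a resonant part of the potential in Subsection~\ref{SUB:res}. In Subsection~\ref{SUB:boot} we reduce the proposition to a deterministic and a probabilistic estimate. These are proved in Subsections~\ref{SUB:det} and~\ref{SUB:prob}. Two lemmas of Fourier analysis are postponed to Subsection~\ref{SUB:tech}.

We fix $A$, then take $R$ large, and finally $N$ large. Constants $C$ do not depend on $R$ or $N$. We set
\[
\ell=\log N,\qquad \tau=R^{-3}\ell^{-1},\qquad \eta=c_0\eps^2,
\]
where $c_0>0$ is a small absolute constant. Let $J_0$ be the dyadic integer in $[\ell^{1/10},2\ell^{1/10})$. Unless stated otherwise $J_0<J\le N$. Thus $\ell\le J^{10}$, and $J$ is as large as we wish compared with $R$. We work on an interval $I=[0,|I|]$ with $|I|\le\tau$. Local functions are evaluated along $u(t)=\Psi_tu_0$.

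\subsection{Function spaces}\label{SUB:spaces}
For a function $f$ on $I$ with values in a Hilbert space, write $f=\sum_{j\ge0}f_j\cos(\pi jt/|I|)$ and set
\[
\|f\|_X^2=\sum_{j\ge0}\jb j^{1+\eta}\|f_j\|^2 .
\]
Then $\sum_j\|f_j\|\le C\|f\|_X$. For a function $h$ on $I$ with values in vectors or operators, set
\[
\|h\|_*=\sup_{\omega,\omega'\in\R}\Big\|\int_I\cos(\omega t+\omega')h(t)\,dt\Big\| .
\]
A product of two such cosines is an average of two others. Hence $\|Bf\|_*\le C\|B\|_*\|f\|_X$ for an operator valued $B$. We also have the Duhamel estimate
\begin{equation}\label{Duh}
\Big\|\int_0^th(t')\,dt'\Big\|_X\le C\|h\|_*^{1-\eta}\big(|I|\,\|h\|_{L^\infty_t}\big)^\eta .
\end{equation}
Indeed, for $j\ge1$ the primitive has coefficients $f_j=-\frac2{\pi j}h_j$, where $h_j=\int_Ih\sin(\pi jt/|I|)\,dt$, and $f_0=-\sum_{j\ge1}f_j$. Use $\|h_j\|\le\|h\|_*$ for $j\le(|I|\|h\|_{L^\infty_t}/\|h\|_*)^2$, and Bessel's inequality for larger $j$.

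Finally, let $\EE_t\phi=\re(e^{-it\Ld^2}\phi)$. This maps $\HH$ to $L^2(\T^2;\R)$, and its adjoint is $\EE_t^*a=e^{it\Ld^2}a$. The imaginary part of $e^{-it\Ld^2}\phi$ is $\EE_t(-i\phi)$.

\subsection{Removing the resonant part}\label{SUB:res}
Let $g$ be tame and $G=G_Jg$. Multiplication by $g_J$ does not become small after integration in time. The reason is that the factor $\xi_J$ in \eqref{Stein} can be paired with the input or with the output. We therefore define, on $L^2(\T^2;\R)$,
\[
(\RR_Jg)\,a=\xi_J\cdot\fint Ga,\qquad \A_Jg=g_J-\RR_Jg-(\RR_Jg)^* .
\]
The operator $\A_Jg$ is symmetric. Since $\xi_J$ has mean zero, $(\A_Jg)1=g_J-\xi_J\cdot\fint G$. This gives two decompositions, one of $g$ as a multiplication operator and one of $g$ as a function:
\begin{align}
g&=\E_{J_0}g+\sum_{J>J_0}\big(\A_Jg+\RR_Jg+(\RR_Jg)^*\big),\label{dec1}\\
g&=\E_{J_0}g+\sum_{L>J_0}(\A_Lg)1+\sum_{L>J_0}\xi_L\cdot\fint G_Lg.\label{dec2}
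\end{align}

Let $\GG_0$ consist of the $b_K$ with $K\le N$, and of the first and second partial derivatives of $\wt v_N$. Let $\GG$ consist of $\GG_0$ and of the components of all $G_Jg$ with $g\in\GG_0$. These $O(\ell^3)$ functions are tame, with uniform constants.

Set $D=500$ and $\mathbf P=\Pi_{J^D}$. Let $\mathcal C_J$ be the finite set of functions $\cos\omega t$ and $\sin\omega t$ with $\omega\in J^{-D}\Z$ and $|\omega|\le J^{3D}$. For $g\in\GG$ and $c\in\mathcal C_J$, consider the operator and the vector
\begin{equation}\label{blocks}
\int_Ic(t)\,\mathbf P\EE_t^*(\A_Jg)\EE_t\mathbf P\,dt,\qquad\qquad
\sqrt\ell\int_Ic(t)\,\mathbf P\EE_t^*(\A_Jg)1\,dt .
\end{equation}
We identify a vector $y$ with the symmetric matrix $\left(\begin{smallmatrix}0&y\\ y^*&0\end{smallmatrix}\right)$. Let $\bA_J$ be the direct sum of all the blocks \eqref{blocks}. It is a real symmetric matrix of size $J^{O(1)}$. The next lemma shows that it controls all frequencies.

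\begin{lemma}\label{LEM:net}
Let $g\in\GG$. Assume that $\xi_J$, $g_J$ and $G_Jg$ have norm at most $J^8$ in $C^1(I\times\T^2)$. Then
\[
\|\EE^*(\A_Jg)\EE\|_*+\sqrt\ell\,\|\EE^*(\A_Jg)1\|_*\le C\|\bA_J\|+J^{-1}.
\]
\end{lemma}

The gain from dispersion comes from the following estimate.

\begin{lemma}\label{LEM:collapse}
Let $b(t,x)\ge0$ satisfy $b\le CJ^{2-\dl}$. Assume that for each $t$, the first bound in \eqref{Omega} holds with $b(t)$ in place of $b_J^*$. Let $W,a$ be real functions with $|W|\le b|a|$. Then the bilinear form
\[
(h,\psi)\in\HH_J\times\HH_{J^D}\longmapsto\int_I\int\Big(W-\fint W\Big)\,\EE_th\;\EE_t\psi\,dx\,dt
\]
has Hilbert--Schmidt norm at most $CJ^{1-50\eps}\big(\int_I\int ba^2\big)^{1/2}$.
\end{lemma}

\subsection{The continuity argument}\label{SUB:boot}
Let $p_J$ be an even integer in $[J^\eta,J^\eta+2]$. Define the following locally Lipschitz functions of $u_0\in\HH_N$:
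\[
z_J=J^\eps\big(\tr\bA_J^{p_J}\big)^{1/p_J},\qquad
\bar q_K=\sup_{t\in I}q_K(u(t)),\qquad
Z_I=\max\Big(\max_Jz_J,\ \max_{R\le K\le N}\bar q_K\Big).
\]

\begin{lemma}\label{LEM:det}
If $Z_I\le2$, then $\|e^{it\Ld^2}S(t)\phi\|_X\le2\|\phi\|_{L^2}$ for all $\phi\in\HH_N$. Moreover, for all $K\le N$ and $\phi\in\HH$,
\begin{equation}\label{Kato}
\int_I\int b_K\,|\EE_t\phi|^2\,dx\,dt\le\|\phi\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{LEM:prob}
On $\{Z_I\le2\}$ we have $|\nabla z_J|\le J^{O(1)}$ and $|\nabla\bar q_K|\le K^{O(1)}$. Moreover,
\begin{equation}\label{gap}
\wt\rho_N\big(z_J\ge\tfrac12,\ Z_I\le2-J^{-\eta}\big)\le e^{-p_J}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{PROP:lin}]
Write $Z=Z_{[0,\tau]}$. Suppose that $Z>1$, while all the $\bar q_K$ are less than $1$ on $[0,\tau]$. Each $z_J$ vanishes for $|I|=0$ and is $J^{O(1)}$-Lipschitz in $|I|$. Consider the first length at which some $z_J$ equals $1$. At the preceding point of a fixed grid with $J^{O(1)}$ points, we have $z_J\ge\frac12$ and $Z_I\le1$. So \eqref{gap} gives
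\begin{equation}\label{exit}
\wt\rho_N\big(Z>1,\ \max_K\bar q_K<1\big)\le\sum_JJ^{O(1)}e^{-p_J}\le\ell^{-2}.
\end{equation}

Let $n=\lceil\ell/R\rceil$, so that $R^{-4}\le n\tau\le1$. Let $\psi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. Set
\[
\Theta=\psi\Big(\max_{0\le j<n}Z\circ\Psi_{j\tau}\Big).
\]
By \eqref{exit}, invariance and Corollary~\ref{COR:static}~(ii),
\[
\wt\rho_N(\Theta\ne1)\le n\ell^{-2}+\sum_{K\ge R}K^{O(1)}e^{-K^\eps/4}\le R^{-20}.
\]

If $\Theta>0$, then Lemma~\ref{LEM:det} applies on each of the $n$ intervals. By expanding in cosines, \eqref{Kato} extends to time dependent $\phi$, with $C\|\phi\|_X^2$ on the right. So the left side of \eqref{linbound} is at most $C^n\|\phi\|_{L^2}^2$.

Finally, Lemma~\ref{LEM:prob} and Corollary~\ref{COR:static}~(ii) show that $\mathbf 1_{\{1\le Z\le3/2\}}\nabla Z$ is bounded in $L^2(\wt\rho_N)$. Hence $\|\nabla\Theta\|_{L^2(\wt\rho_N)}\le nC^n$. For large $R$ and $N$ we have $nC^n\le N^{\dl/10}$, which completes the proof.
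\end{proof}

\subsection{Proof of the deterministic estimate}\label{SUB:det}

\begin{proof}[Proof of Lemma~\ref{LEM:det}]
\textbf{Step 1: first consequences of $Z_I\le2$.} The bounds $\bar q_K\le2$ and Lemma~\ref{LEM:tame}~(i) give, on $I$,
\begin{equation}\label{mass}
\int b_K^*\le CR^2\quad(K\le N),\qquad \|\xi_K\|_{L^2}\le C\quad(R<K\le N),\qquad \|u_R\|_{L^2}\le2R .
\end{equation}
Let $J\ge J_0$. By \eqref{dtxi}, each $\xi_L$ with $L\le J$ has $C^1_{t,x}$ norm at most $J^4$. Hence the tame functions of level $J$ have $C^1_{t,x}$ norm at most $J^8$. Lemma~\ref{LEM:net} now gives, for $g\in\GG$ and $J>J_0$,
\begin{equation}\label{small}
\|\EE^*(\A_Jg)\EE\|_*\le CJ^{-\eps},\qquad \|\EE^*(\A_Jg)1\|_*\le C\ell^{-\frac12}J^{-\eps}.
\end{equation}
Also, $|\fint G_Jg|\le CR^2$ by \eqref{mass}.

\smallskip\noindent\textbf{Step 2: the dyadic pieces of the solution.} We claim that
\begin{equation}\label{xiX}
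\|e^{it\Ld^2}\xi_J\|_X\le C .
\end{equation}
The forcing term in the equation for $\xi_J$ is $\Delta_J\partial_J\wt v_N$. Apply \eqref{dec2} to the two components of $\partial_J\wt v_N$. By \eqref{Duh} and \eqref{small}, the three terms contribute at most
\[
C\tau J_0^2,\qquad \sum_{L>J_0}L^{-\eps(1-\eta)}\big(L^{O(1)}\big)^\eta,\qquad C\tau R^2 .
\]
All three are small, and \eqref{xiX} follows from \eqref{mass}.

\smallskip\noindent\textbf{Step 3: sums of dyadic blocks.} Let $B=\sum_{K,K'}\Delta_{K'}g^{K,K'}\Delta_K$, where $g^{K,K'}\in\GG_0\cup\{0\}$. We claim that $B=B^0+\sum_{J>J_0}B^J$ with
\begin{equation}\label{B}
\|B^0(t)\|\le CR^2\ell,\qquad \|B^J(t)\|\le J^{O(1)},\qquad \|\EE^*B^J\EE\|_*\le J^{-\eps/2}.
\end{equation}

We first explain how to sum over $K$ and $K'$. If $\|h\|_{C^1}\le J^8$, then $\|\Delta_Kh\|_{L^2}\le CJ^8/K$, and $\|\Delta_{K'}h\Delta_K\|\le CJ^8/K$ when $K\ge4K'$. The blocks with $K/K'\in\{\frac12,1,2\}$ form three orthogonal families. There are $O(\log^2J)$ blocks with $K,K'\le J^{40}$. So for terms of level $J$, summing the blocks costs a factor $C\log^2J$ and an additive error $J^{-20}$.

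Now insert \eqref{dec1}. The terms $\E_{J_0}g^{K,K'}$ give an operator of norm at most $J_0^3\le\ell$, which we put in $B^0$. The terms $\A_Jg^{K,K'}$ go into $B^J$, and \eqref{small} gives the required bound.

It remains to treat the terms $\RR_J$; their adjoints are treated in the same way. Only $K'=J$ contributes, and we get the operator
\[
a\longmapsto\sum_J\xi_J\cdot\fint\Big(\sum_K\Delta_KG_Jg^{K,J}\Big)a .
\]
The ranges for different $J$ are orthogonal, and there are $O(\ell)$ values of $J$. Apply \eqref{dec2} to the components of $G_Jg^{K,J}$, which belong to $\GG$. The first term of \eqref{dec2} gives an operator of norm at most $C\sqrt\ell\,J_0^3\le\ell$. In the third term only $K=L$ contributes, and the norm is at most $CR^2\sum_J\|\xi_J\|_{L^2}^2\le CR^2\ell$. Both go into $B^0$.

We put the term of index $L$ in the second sum of \eqref{dec2} into $B^L$. To estimate it, take $a=\EE_t\phi$ with $\|\phi\|_{L^2}=1$. By \eqref{small}, the scalar $r(t)$ which multiplies $\xi_J^j$ satisfies $\|r\|_*\le C\ell^{-1/2}L^{-\eps}\log^2L$. Let $\zeta=e^{it\Ld^2}\xi_J$. Then $\EE_t^*\xi_J^j$ is a linear combination of $\zeta(t)$ and $e^{2it\Ld^2}\bar\zeta(t)$. For a constant vector $\zeta_0$, working with one Fourier mode at a time gives $\|r\,e^{2it\Ld^2}\zeta_0\|_*\le2\|r\|_*\|\zeta_0\|_{L^2}$. Expanding $\zeta$ in cosines and using \eqref{xiX}, we get $\|r\,\EE^*\xi_J^j\|_*\le C\|r\|_*$. The orthogonal sum over $J$ costs a factor $C\sqrt\ell$. This proves \eqref{B}.

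\smallskip\noindent\textbf{Step 4: conclusion.} By \eqref{B} and \eqref{Duh}, both $\|\EE^*B\EE\|_*$ and the norm of $f\mapsto\int_0^t\EE^*B\EE f$ on $X$ are at most
\[
C\big(R^2\ell\tau+J_0^{-\eps/4}\big)\le CR^{-1}.
\]
When all the coefficients of $B$ are equal to one of the functions $b_K$, the operator $B$ is multiplication by that function. This gives \eqref{Kato}.

The Hessian of $\wt V_N$ is a $2\times2$ matrix of operators of the form $B$, acting on the real and imaginary parts. Their coefficients are the second derivatives of $\wt v_N$. So $f=e^{it\Ld^2}S(t)\phi$ solves an integral equation $f=\phi+\mathcal Kf$ with $\|\mathcal K\|_{X\to X}\le\frac12$. This proves the lemma.
\end{proof}

\subsection{Proof of the probabilistic estimate}\label{SUB:prob}

\begin{proof}[Proof of Lemma~\ref{LEM:prob}]
Expectations and $L^p$ norms of random variables now refer to $\wt\rho_N$. Let $(e_k)$ be an orthonormal basis of $\HH_N$. The bound on $\nabla\bar q_K$ follows from Lemma~\ref{LEM:det}, because $q_K$ is $K^{O(1)}$-Lipschitz.

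\smallskip\noindent\textbf{Step 1: integration by parts at each time.} For real functions $f,G$, define the symmetric operator
\[
\TT(f,G)\,a=fGa-f\fint Ga-G\fint fa .
\]
Let $g\in\GG$, $G=G_Jg$ and $\Gamma=\Delta_J\Ld^{-2}$. By \eqref{Stein}, $\A_Jg=\sum_j\TT(\xi_J^j,G^j)-s_J\dv G$. We integrate by parts in the explicit factor $\xi_J$, whose covariance under $\mu$ is $\Gamma$. For a Lipschitz function $Y$ with compact support, this gives
\begin{equation}\label{IBP0}
\E[Y\A_Jg]=\E\sum_j\TT\big((\Gamma\nabla Y)^j,G^j\big)+\E[Y\mathcal D],
\end{equation}
where
\[
\mathcal D=-\sum_j\TT\big((\Gamma\partial_J\wt v_N)^j,G^j\big)-\frac1{4\pi^2}\big(\Gamma\circ\dv G+\dv G\circ\Gamma\big).
\]
The first part of $\mathcal D$ comes from the density of $\wt\rho_N$. When the derivative falls on $G$, it produces the second part of $\mathcal D$ and the term $s_J\dv G$, which cancels.

The measure is invariant. So we may apply \eqref{IBP0} at time $t$, to the function $Y\circ\Psi_{-t}$, and use \eqref{sympl}. Integrating in $t$ as in \eqref{blocks}, we obtain
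\begin{equation}\label{IBP}
\E[Y\bA_J]=\E\sum_k(\partial_{e_k}Y)\,U_k+\E[Y\mathbf D].
\end{equation}
Here the symmetric matrices $U_k$ and $\mathbf D$ are built as in \eqref{blocks}, with $\A_Jg$ replaced respectively by
\[
\sum_j\TT\big((-i\Gamma S(t)\,ie_k)^j,G^j\big)\qquad\text{and}\qquad\mathcal D .
\]
Let also $U'_k=\partial_{e_k}\bA_J$, and set
\[
\mathsf u=\Big\|\sum_kU_k^2\Big\|^{\frac12},\qquad \mathsf u'=\Big\|\sum_k(U'_k)^2\Big\|^{\frac12}.
\]

\smallskip\noindent\textbf{Step 2: pathwise bounds.} For a large absolute constant $m$, let
\[
\mathfrak e_J=1+J^m\big|\{t\in I:u(t)\notin\Omega_J\}\big|.
\]
By Corollary~\ref{COR:static}~(iii) and invariance, for all $J$ and $q\ge2$,
\begin{equation}\label{eJ}
\|\mathfrak e_J\|_q\le1+CJ^me^{-J^\eps/2q}\le Cq^{m/\eps}.
\end{equation}
We claim that on $\{Z_I\le2\}$,
\begin{equation}\label{kernels}
\mathsf u\le J^{-1-40\eps}\mathfrak e_J,\qquad \mathsf u'\le J^{1+2\eps}\mathfrak e_J,\qquad \|\mathbf D\|\le J^{-40\eps}\mathfrak e_J .
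\end{equation}
All integrands are $J^{O(1)}$, so the times with $u(t)\notin\Omega_J$ are accounted for by $\mathfrak e_J$. We discard these times.

In every block of \eqref{blocks}, the operator is applied either to $a=\EE_t\phi$ with $\|\phi\|_{L^2}\le1$, or to the constant $a=\sqrt\ell$. By \eqref{Kato}, Lemma~\ref{LEM:tame}~(i) and \eqref{mass}, in both cases
\begin{equation}\label{anorm}
\int_I\int(1+b_J^*)\,a^2\,dx\,dt\le CJ^\eps .
\end{equation}
The result is tested against $\EE_t\psi$ with $\psi\in\HH_{J^D}$. Thus $\mathsf u$ and $\mathsf u'$ are suprema, over the blocks and over such $a$, of Hilbert--Schmidt norms of bilinear forms in $(e_k,\psi)$.

The vector $e_k$ enters through functions $\EE_th(t)$ with $h(t)\in\HH_J$. By Lemma~\ref{LEM:det}, the map $e_k\mapsto h$ has norm at most $CJ^{-2}$ from $\HH_N$ to $X$ in the case of $\mathsf u$. In the case of $\mathsf u'$ its norm is at most $C$. The functions $\jb j^{-(1+\eta)/2}\cos(\pi jt/|I|)$ form an orthonormal basis of the scalar space $X$, and the squares of their sup norms are summable. So it is enough to bound the Hilbert--Schmidt norms for constant $h\in\HH_J$, allowing an extra factor bounded by $1$ which depends only on $t$.

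Two types of forms occur:
\[
\mathrm I(W)=\int_I\int W\,\EE_th\,\EE_t\psi\,dx\,dt,\qquad
\mathrm{II}(W_1,W_2)=\int_I\jb{W_1,\EE_th}\jb{W_2,\EE_t\psi}\,dt .
\]
We bound $\mathrm I(W-\fint W)$ by Lemma~\ref{LEM:collapse}. The triangle inequality in $t$ gives
\[
\Big\|\mathrm I\Big(\fint W\Big)\Big\|_{HS}\le CJ\int_I\Big|\fint W\Big|dt,\qquad
\|\mathrm{II}(W_1,W_2)\|_{HS}\le\int_I\|W_1\|_{L^2}\|W_2\|_{L^2}\,dt .
\]

For $\mathsf u$, the form is $\mathrm I(G^ja-\fint G^ja)-\frac1{4\pi^2}\mathrm{II}(a,G^j)$. We have $|G|\le Cb_J^*$ and $\|G\|_{L^2}\le CRJ^{1-\dl/2}$. With \eqref{anorm}, the Hilbert--Schmidt norm is at most $CJ^{1-49\eps}$. This gives the first bound in \eqref{kernels}.

For $\mathsf u'$, we differentiate $g_J$, $\xi_J$ and $G$ in the definition of $\A_Jg$. This produces $O(\log J)$ forms of the types
\[
\mathrm I(Ha),\quad \mathrm I\Big(\fint Ha\Big),\quad \mathrm I\Big(H\fint\xi_J^ja\Big),\quad \mathrm{II}(a,H),\quad \mathrm{II}(Ha,\xi_J^j),
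\]
where $|H|\le Cb_J^*$. By \eqref{mass}, \eqref{anorm} and the Cauchy--Schwarz inequality, each has norm at most $CR^2J^{1+\eps}$. This gives the second bound.

For $\mathbf D$, use the second bound in \eqref{Omega}, the estimate $\|\Gamma\|\,\|\dv G\|_\infty\le CJ^{-\dl}$, and again \eqref{mass} and \eqref{anorm}. The result is $CRJ^{-\dl/2+\eps}$. This completes the proof of \eqref{kernels}.

The size of $\bA_J$ raised to the power $1/p_J$ is bounded. So \eqref{kernels} also gives
\begin{equation}\label{gradz}
|\nabla z_J|\le CJ^{1+3\eps}\mathfrak e_J\le J^{O(1)}\qquad\text{on }\{Z_I\le2\}.
\end{equation}

\smallskip\noindent\textbf{Step 3: the moment inequality.} Write $p=p_J$ and $\bA=\bA_J$. Let $\Upsilon$ be a Lipschitz function with values in $[0,1]$, supported in the compact set $\{Z_I\le2\}$. Set $y=\Upsilon(\tr\bA^p)^{1/p}$. For $0\le j\le p-2$ we have
\[
\Big|\sum_k\tr\big(U_k\bA^jU'_k\bA^{p-2-j}\big)\Big|\le\mathsf u\,\mathsf u'\,\tr\bA^{p-2}.
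\]
To see this, diagonalize $\bA$, apply Young's inequality to the product of the two eigenvalue factors, and use the Cauchy--Schwarz inequality in the other indices. We also have $\|\sum_kx_kU_k\|\le\mathsf u|x|$ for every vector $x$.

Apply \eqref{IBP} to the entries of $\Upsilon^p\bA^{p-1}$ and take the trace. We get
\[
\E y^p\le Cp\,\E\big[y^{p-2}\,\mathsf u\mathsf u'\big]+Cp\,\E\big[y^{p-1}\,\mathsf u|\nabla\Upsilon|\big]+C\,\E\big[y^{p-1}\|\mathbf D\|\big].
\]
By \eqref{eJ} and the choice of $\eta$, we have $\|\mathfrak e_L\|_{2p}\le J^\eps$ for every $L>J_0$. H\"older's inequality and \eqref{kernels} therefore give
\begin{equation}\label{moment}
\|\Upsilon z_J\|_p=J^\eps\|y\|_p\le J^{-10\eps}+J^{-1-30\eps}\|\nabla\Upsilon\|_{2p}.
\end{equation}

\smallskip\noindent\textbf{Step 4: induction from high to low frequencies.} Assume \eqref{gap} for all scales in $(J,N]$; for $J=N$ there is nothing to assume. Let $\Upsilon$ be a $CJ^\eta$-Lipschitz function of $Z_I$, equal to $1$ for $Z_I\le2-J^{-\eta}$ and to $0$ for $Z_I\ge2-(2J)^{-\eta}$. Almost everywhere,
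\[
|\nabla\Upsilon|\le CJ^\eta\,\mathbf 1_{\{Z_I\le2-(2J)^{-\eta}\}}\Big(\sum_L\mathbf 1_{\{z_L\ge1\}}|\nabla z_L|+\sum_K\mathbf 1_{\{\bar q_K\ge1\}}|\nabla\bar q_K|\Big).
\]
We estimate the sums in $L^{2p}$, on the event in front of the parenthesis.
\begin{itemize}
\item By \eqref{gradz}, the terms with $L\le J^{1+\eps}$ contribute at most $J^{1+6\eps}$.
\item By the induction hypothesis, the terms with $L>J^{1+\eps}$ contribute at most $\sum_LL^{O(1)}e^{-p_L/2p}$. This is bounded, because $p_L/p\ge cL^{\eta\eps/2}$ for such $L$.
\item By Corollary~\ref{COR:static}~(ii), the second sum contributes at most $\sum_KK^{O(1)}e^{-K^\eps/8p}\le J^\eps$.
\end{itemize}
Hence $\|\nabla\Upsilon\|_{2p}\le J^{1+7\eps}$, and \eqref{moment} gives $\|\Upsilon z_J\|_p\le2J^{-10\eps}$. Markov's inequality yields \eqref{gap} at scale $J$.
\end{proof}

\subsection{Two technical lemmas}\label{SUB:tech}
For a function $W$ on $I\times\T^2$ we write
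\[
\widehat W(n,\lambda)=\int_I\fint W(t,x)\,e^{i(\lambda t-n\cdot x)}\,dx\,dt .
\]

\begin{proof}[Proof of Lemma~\ref{LEM:collapse}]
Expand $h$ and $\psi$ in the Fourier basis. Since $W$ is real, the square of the Hilbert--Schmidt norm is at most
\[
C\sum_\pm\ \sum_{\substack{|k'|_\infty\le J,\ |k|_\infty\le J^D\\ k\pm k'\ne0}}\big|\widehat W\big(k\pm k',\jb k^2\pm\jb{k'}^2\big)\big|^2 .
\]
We count the pairs $(k,k')$ which give the same $(n,\lambda)\in\Z^2\times\Z$. For the sign $+$, the integer $|2k'-n|^2$ is determined and is $J^{O(1)}$. The divisor bound then gives $O(J^{\dl/2})$ pairs. For the sign $-$, write $n\in\Z\theta$ with $\theta$ primitive. Then $k'\cdot\theta$ is determined, so there are $O(1+J/|\theta|)$ pairs. This is $O(J^{\dl/2})$ unless $|\theta|\le J^{1-\dl/2}$.

Plancherel's theorem on $[0,2\pi]\times\T^2$ now bounds the sum by
\[
C\int_I\Big(J^{\dl/2}\|W\|_{L^2}^2+\sum_{|\theta|\le J^{1-\dl/2}}\frac J{|\theta|}\|P_\theta W\|_{L^2}^2\Big)dt .
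\]
We have $\|W\|_{L^2}^2\le CJ^{2-\dl}\int ba^2$. Since $P_\theta$ is an average, $|P_\theta W|^2\le P_\theta(b)\,P_\theta(ba^2)$. Hence $\|P_\theta W\|_{L^2}^2\le\|P_\theta b\|_\infty\int ba^2$. The claim follows from \eqref{Omega}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:net}]
Write $\A=\A_Jg$. The operator $\mathbf P\EE_t^*\A\EE_t\mathbf P$ has norm $O(J^{16})$, and its time derivative has norm $O(J^{2D+16})$. An integration by parts shows that the time frequencies $|\omega|>J^{3D}$ are negligible. The other frequencies are well approximated by those of $\mathcal C_J$. Thus
\[
\mathfrak n:=\|\mathbf P\EE^*\A\EE\mathbf P\|_*\le C\|\bA_J\|+J^{-20}.
\]
The same argument applies to the vector $\sqrt\ell\,\mathbf P\EE^*\A1$. There we can remove $\mathbf P$ at once, because $\|(1-\mathbf P)\A1\|_{L^2}\le CJ^{8-D}$ and $\ell\le J^{10}$.

It remains to remove $\mathbf P$ from the operator. Let $M=J^{40}$, and replace $g_J$ and $G_Jg$ by their Fej\'er means of order $M$ in $x$. This changes $\A$ by $O(J^{-20})$. By almost orthogonality, it then suffices to consider inputs with frequencies in a square $k_0+[-M,M]^2$, where $k_0\in\Z^2$. If $|k_0|\le M^{10}$, the input and the output lie in the range of $\mathbf P$, and there is nothing to prove.

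If $|k_0|\ge M^{10}$, then $\A$ acts on such inputs as multiplication by $g_J$. Moreover
\[
\EE_t^*g_J\EE_t\phi=\tfrac12e^{it\Ld^2}g_J\big(e^{-it\Ld^2}\phi+e^{it\Ld^2}\bar\phi\big).
\]
After integration against a cosine, this is a combination of four matrices of the form
\begin{equation}\label{frame}
\Big(\widehat{g_J}\big(\pm(l-l'),\ \lambda(l\mp l')+|l|^2\mp|l'|^2\big)\Big)_{|l|_\infty\le2M,\ |l'|_\infty\le M},
\qquad \lambda(m)=\omega+2k_0\cdot m,
\end{equation}
with $\omega\in\R$. Conversely, each matrix \eqref{frame} can be recovered by separating the complex linear and antilinear parts and combining a cosine with a sine. So when $M^{10}\le|k_0|\le2M^{10}$, its norm is at most $C\mathfrak n+CJ^{-20}$ for every $\omega$. We reduce the general case to this one.

We have $|\widehat{g_J}(n,\lambda)|\le CJ^8/|\lambda|$. The entries of \eqref{frame} with $|\lambda(l\mp l')|>M^5$ therefore contribute $O(J^8M^{-3})$ to the norm. Up to this error, the matrix depends only on the set
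\[
\mathcal S=\{m\in\Z^2:\ |m|_\infty\le3M,\ |\lambda(m)|\le M^5\}
\]
and on the values of $\lambda$ on $\mathcal S$. If $\mathcal S$ had three points not on a line, we would have $|k_0|\le CM^6$. So $\mathcal S$ lies on a line, and we may assume that it is not empty.

If $\mathcal S$ is a single point, replace $k_0$ by $(M^{10},M^8)$. Otherwise let $\theta$ be the primitive direction of the line, so that $|\theta|\le CM$ and $|k_0\cdot\theta|\le M^5$. In that case replace $k_0$ by a point of $k_0+\Z\theta^\perp$ whose norm lies in $[M^{10},2M^{10}]$. In both cases, adjust $\omega$ so that $\lambda$ is unchanged at the point or on the line. At all other $m$ with $|m|_\infty\le3M$, the new function satisfies $|\lambda(m)|\ge M^7$. Hence $\mathcal S$ and the values of $\lambda$ on it are unchanged. This completes the proof of Lemma~\ref{LEM:net}, and with it the proof of Theorem~\ref{THM:main}.
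\end{proof}

\end{document}
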